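# Closed character formulas for the discrete series of affine Hecke algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ciubotaru, Kato and Kato compute the characters of discrete series of classical affine Hecke algebras by a double recursion, crossing one wall of the parameter space at a time. We prove a formula that crosses all walls at once and holds for every root system. In classical types we solve the recursion completely. At all parameters, we express the class in the Grothendieck group, the weight character and the Weyl group character of every discrete series by explicit determinants.

## 1. Introduction

### 1.1 Previous results

The source paper [CKK] has two main results, both for classical types.

**(I)** A formula for the change of a discrete series across one wall. It yields an algorithm, recursive in the rank and the parameter, for the characters of tempered modules.

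**(II)** The rational constant in the formal degree is $\pm1$.

The strongest related results I know are the following.

* Opdam and Solleveld [OS2] classified the discrete series for all positive parameters. Ciubotaru and Opdam [CO] showed that the families of discrete series persist across walls, up to sign and *modulo properly induced modules*. They also determined the formal degree constants in all types. This settles (II), but leaves the induced terms, and hence the characters, undetermined.
* Kato [Ka] refined (I) to graded Weyl group characters in type BC, still one wall at a time.
* At parameters of geometric origin there are the Lusztig–Shoji algorithm and Lusztig's algorithm for composition multiplicities. In classical types there are also combinatorial formulas for Weyl group multiplicities (Shoji, Waldspurger, D. Kim, La) and Atobe's algorithm for Jacquet modules.
* Determinantal formulas in the Grothendieck group are known for ladder representations (Tadić and Lapid–Mínguez for $GL_n$, Atobe for classical groups). In classical types these include only special discrete series.

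This paper improves (I). To my knowledge Theorem 1, the character formula in Theorem 2, Theorem 3(b)–(d) and Corollary 4 are new. I had no access to the literature, so references and comparisons are from memory.

### 1.2 Results for all root systems

Let $(X,R,Y,R^\vee)$ be a reduced semisimple root datum. Let $W$ be its Weyl group, $\alpha_i$ ($i\in I=\{1,\dots,n\}$) its simple roots, and $\varpi_i\in V=X\otimes\mathbb R$ its fundamental weights. Let $H=H(v)$ be the Hecke algebra of $X\rtimes W$, with parameters $v_s>0$ and relations $(N_s-v_s)(N_s+v_s^{-1})=0$. The Bernstein elements satisfy $\theta_x=N_x$ for dominant $x$.

Modules are finite dimensional, and $\mathcal G(H)$ is their Grothendieck group. For $P\subset I$, let $H_P$ be the subalgebra generated by all $\theta_x$ and the $N_i$ with $i\in P$. Write $i_P$ for induction from $H_P$ and $r_P$ for restriction to it.

A module $M$ is the sum of its generalized weight spaces $M_t$, where $t\in T=\operatorname{Hom}(X,\mathbb C^\times)$. Put $\operatorname{ch}M=\sum_t(\dim M_t)e^t$. Define $\nu_t\in V^*$ by $\nu_t(x)=\log|t(x)|$, and set
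$$B(t)=\{i:\nu_t(\varpi_i)>0\},\qquad D(w)=\{i:w\alpha_i<0\}.$$
The module $M$ is *tempered* if $B(t)=\emptyset$ for all its weights. It is a *discrete series* if it is irreducible and $\nu_t(\varpi_i)<0$ for all its weights and all $i$.

For $J\subset I$ put $M^J=\bigoplus_{B(t)\supset J}M_t$. The condition on $t$ is $W_{I\setminus J}$-invariant, so $M^J$ is a direct summand of $r_{I\setminus J}M$. Define
$$\Lambda[M]=\sum_{J\subset I}(-1)^{|J|}\,[\,i_{I\setminus J}M^J\,].\tag{1}$$
This definition is modelled on Arthur's truncation operator. With $M$ in place of $M^J$ it is, up to sign, the duality of S.-I. Kato and Aubert.

**Theorem 1.** *The operator $\Lambda$ is the projection of $\mathcal G(H)$ onto the span of the tempered modules, along the span of the non-tempered Langlands standard modules. Moreover*
$$\operatorname{ch}\Lambda[M]=\sum_t(-1)^{|B(t)|}\dim M_t\sum_{w\in W,\ D(w)=B(t)}e^{wt}.\tag{2}$$

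Now let $R$ be irreducible and $X=\mathbb ZR$, so that $H$ is the Hecke algebra of an irreducible affine Coxeter group. Call $v$ *very general* if the $v_s$, one for each conjugacy class, are algebraically independent over $\mathbb Q$.

A *monomial point* $r$ is a homomorphism from $X$ to the group of formal expressions $\zeta\prod_s\mathbf v_s^{\rho_s}$, with $\zeta$ a root of unity and $\rho_s\in\mathbb Q$. It has a value $r(v')\in T$ at each positive parameter $v'$. Residual points are recalled in §2.

**Theorem 2.** *Let $\delta_1,\dots,\delta_N$ be the discrete series at one very general parameter $v$. Write $\operatorname{ch}\delta_a=\sum_{r\in Wr_a}n_{a,r}e^{r(v)}$ with $r_a$ a monomial point. Let $v'$ be any positive parameter. The discrete series $\delta'_a$ of $H(v')$ are indexed by those $a$ for which $r_a(v')$ is residual, and*
$$\operatorname{ch}\delta'_a=\pm\sum_{r\in Wr_a}(-1)^{|B(r(v'))|}\,n_{a,r}\sum_{D(w)=B(r(v'))}e^{w\,r(v')}.$$
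*More precisely, $[\delta'_a]=\pm\Lambda[M_a]$ for any transport $M_a$ of $\delta_a$ to $v'$, as defined in §4.*

The indexing is known [OS2, CO]; the formula is the new part. It includes $F_4$ and $G_2$ with unequal parameters. It takes the characters at one parameter as input, and in classical types we can supply that input and evaluate the result.

### 1.3 Results for classical types

Fix $q>1$ and $m_\pm\in\mathbb R$. Let $H_n$ be the algebra $\mathbb H_n(q,q^{m_+},q^{m_-})$ of [CKK]. Thus $X=\mathbb Z^n$, $R=B_n$, $W=W_n$, $v_0=q^{m_-/2}$, $v_n=q^{m_+/2}$, and the other $v_i$ equal $q^{1/2}$. Put
$$m_1=\tfrac12(m_-+m_+),\quad m_2=\tfrac12(m_--m_+),\quad z_1(c)=q^{-m_1-c},\quad z_2(c)=-q^{-m_2-c}.$$

We regard weights as words in the alphabet $\mathbb C^\times$ and multiply them by the commutative shuffle product $*$. Let $\mathcal R$ be the sum of the Grothendieck groups of the affine Hecke algebras of the $GL_k$. It is a commutative ring under induction, and it acts on $\bigoplus_n\mathcal G(H_n)$ by parabolic induction $\rtimes$.

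Label the irreducible $W_n$-modules $\{\alpha,\beta\}$ as in [CKK], with $\{(n),\emptyset\}$ trivial. Encode the $W_n$-character of $M$ by
$$\operatorname{Fr}M=\sum_{\alpha,\beta}[M:\{\alpha,\beta\}\otimes\mathrm{sgn}]\;s_\alpha(\mathbf x)s_\beta(\mathbf y).$$

Sending $N_0\mapsto-v_0^{-1}$ and fixing the other generators maps $H_n$ onto the finite Hecke algebra of $W_n$. For a bipartition $\boldsymbol\lambda=(\lambda^1,\lambda^2)$ of $n$, let $S^{\boldsymbol\lambda}$ be the pullback of the module corresponding to $\{\lambda^1,\lambda^2\}\otimes\mathrm{sgn}$.

For $p=1,2$ and integers $b>a$, let
$$\mathsf u_p(b,a)=(z_p(b),z_p(b-1),\dots,z_p(a+1)).$$
Let $Z_p(b,a)$ and $Z_p^*(b,a)\in\mathcal R$ be the one-dimensional modules whose weights are this word and its reverse. All three symbols mean $1$ if $b=a$ and $0$ if $b<a$. For an integer $K\ge0$ define
$$E_p^K(b,a)=\sum_{k=0}^K(-1)^{b-a-k}Z_p(b,b-k)\,Z_p^*(b-k,a),$$
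$$\mathsf g_p^K(b,a)=(-1)^{|J|}\sum_{w\in W_{b-a},\ D(w)=J}w\,\mathsf u_p(b,a),\qquad J=\{k:K<k\le b-a\},$$
$$G_N^K(\mathbf x;\mathbf y)=\sum_{k=0}^K(-1)^{N-k}h_k(\mathbf x,\mathbf y)\,e_{N-k}(\mathbf y).$$
Here $\mathsf g_p^K(b,a)=0$ for $b<a$, and $h_k,e_k$ are the complete and elementary symmetric functions.

For a cell $(i,j)$ of a partition $\lambda$ with transpose $\lambda'$, put $d(i,j)=\lambda_i-i+j-\lambda'_j$. Consider the $n$ numbers $2m_p+d(\square)$, for $\square\in\lambda^p$ and $p=1,2$. Call $\boldsymbol\lambda$ *regular* if none of them is zero. Let $\epsilon(\boldsymbol\lambda)$ be $(-1)$ raised to the number of negative ones. Finally put
$$b_i^p=\lambda_i^p-i,\qquad K_p(b)=\max(0,\lfloor2m_p\rfloor+2b+1),\qquad K_i^p=K_p(b_i^p).$$

**Theorem 3.** *For all real $m_\pm$ the following hold, with determinants indexed by $1\le i,j\le n$.*

*(a) The discrete series of $H_n$ are the classes $\delta_{\boldsymbol\lambda}=\epsilon(\boldsymbol\lambda)\Lambda[S^{\boldsymbol\lambda}]$ with $\boldsymbol\lambda$ regular. They are pairwise distinct.*

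*(b) In $\mathcal G(H_n)$,*
$$\delta_{\boldsymbol\lambda}=\epsilon(\boldsymbol\lambda)\sum_{\boldsymbol\mu\subset\boldsymbol\lambda}\ \prod_{p=1}^2\det\Big(E_p^{K_i^p}(b_i^p,\mu_j^p-j)\Big)\rtimes S^{\boldsymbol\mu}.$$

*(c) In the shuffle algebra,*
$$\operatorname{ch}\delta_{\boldsymbol\lambda}=\epsilon(\boldsymbol\lambda)\det\Big(\mathsf g_1^{K_i^1}(b_i^1,-j)\Big)*\det\Big(\mathsf g_2^{K_i^2}(b_i^2,-j)\Big).$$

*(d) The Weyl group character is*
$$\operatorname{Fr}\delta_{\boldsymbol\lambda}=\epsilon(\boldsymbol\lambda)\det\Big(G^{K_i^1}_{\lambda_i^1-i+j}(\mathbf x;\mathbf y)\Big)\det\Big(G^{K_i^2}_{\lambda_i^2-i+j}(\mathbf y;\mathbf x)\Big).$$

When $m_+=m_-=m$ is generic, $\delta_{(\lambda,\emptyset)}$ is the module $\mathsf{ds}_m(\lambda)$ of [CKK]. The output of their algorithm is therefore a single truncated Jacobi–Trudi determinant. Corollary 4 extends this to their other tempered modules.

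We also obtain a cancellation-free hook formula (5) for the formal degrees. It is deduced from (II) and sharpens only its form.

## 2. Quoted results

Facts (F4)–(F6) are stated for the Coxeter case.

**(F1) Induction** (see [CH]; the arguments are those of [BDK, §5]). We have $\operatorname{ch}i_PM=\sum_{D(w)\cap P=\emptyset}w\operatorname{ch}M$. In Grothendieck groups,
$$r_Qi_PM=\sum_w i^Q_{wL}(w\cdot r_LM),\qquad L=P\cap w^{-1}Q.$$
Here $w$ runs over the minimal representatives of $W_Q\backslash W/W_P$, and $i^Q$ denotes induction to $H_Q$. Also $[i_{wL}(w\cdot N)]=[i_LN]$ whenever $w$ carries the simple roots in $L$ to simple roots.

**(F2) Langlands classification** ([Ev], [So, §2.2]). The standard modules form a $\mathbb Z$-basis of $\mathcal G(H)$. Each is either irreducible and tempered, or has the form $i_PN$, where $P\ne I$ and all weights $t$ of $N$ give the same nonzero restriction of $\nu_t$ to $\operatorname{span}(\varpi_j:j\notin P)$.

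**(F3) Residual points** ([O1], [O2], [DO]). Let $v_\alpha,v_\alpha^*$ be the parameters of the reflections in the hyperplanes $\alpha^\vee=0$ and $\alpha^\vee=1$. A point $t$ is *residual* if, with $\alpha$ ranging over $R$,
$$\#\{t(\alpha)=v_\alpha v_\alpha^*\}+\#\{t(\alpha)=-v_\alpha/v_\alpha^*\}-\#\{t(\alpha)=\pm1\}=n.$$
Every residual point is the value of a monomial point. The orbit $Wt$ is the central character of a discrete series if and only if $t$ is residual. In that case every irreducible tempered module with central character $Wt$ is a discrete series. (The other tempered modules have central characters on tempered residual cosets of positive dimension, and these contain no residual point.)

**(F4) Euler–Poincaré pairing** ([OS1, §3]). Let $\widetilde S$ be the set of simple affine reflections. For $J\subsetneq\widetilde S$, let $H^f_J$ be the corresponding finite Hecke algebra. Then
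$$\mathrm{EP}(M,N):=\sum_i(-1)^i\dim\operatorname{Ext}_H^i(M,N)=\sum_{J\subsetneq\widetilde S}(-1)^{n-|J|}\dim\operatorname{Hom}_{H^f_J}(M,N).$$
Properly induced modules lie in the radical of this symmetric form, and distinct central characters are orthogonal. If $\delta$ is a discrete series and $\pi$ is irreducible tempered, then $\mathrm{EP}(\delta,\pi)$ is $1$ for $\pi\cong\delta$ and $0$ otherwise.

The irreducible characters of $H^f_J$ are indexed by $\gamma\in\operatorname{Irr}W_J$, and their values on the $N_w$ are integral Laurent polynomials in $v$ [GP]. Call the collection of all multiplicities $[M:\gamma]$ the *type* of $M$. Thus EP depends only on types. The type is locally constant in any family with continuous traces.

**(F5) Deformation** ([OS2, §3]). Every discrete series of $H(v')$ belongs to a family of discrete series, defined for all parameters near $v'$, in which the traces of the $N_w$ are continuous.

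**(F6) Formal degrees** ([OS1, §3], [CKK, §4.1]). Let $c_\gamma$ be the Schur element of $\gamma$. Then
$$\Phi(M):=\sum_{J\subsetneq\widetilde S}(-1)^{n-|J|}\sum_{\gamma\in\operatorname{Irr}W_J}\frac{[M:\gamma]}{c_\gamma}=\int\mathrm{EP}(M,\pi)\,d\mu_{\rm Pl}(\pi).$$
The atoms of the Plancherel measure are the discrete series. Hence $\Phi(\delta)=\operatorname{fd}(\delta)>0$ for a discrete series $\delta$. Also $\Phi$ vanishes on properly induced modules and on modules with non-residual central character.

## 3. Proof of Theorem 1

A *face* is a relatively open cone of the Coxeter fan in $V$, including $\{0\}$. For a cone $C$ and a linear form $\nu$, write $\nu\succ C$ if $\nu>0$ on $\overline C\setminus\{0\}$. The next lemma is in the spirit of Langlands' combinatorial lemma and of [GKM, Appendix A].

**Lemma 3.1.** *Let $\Omega$ be a relatively open convex polyhedral cone that is a union of faces. Suppose $\overline\Omega$ contains exactly one line through $0$, and $\nu$ is nonzero on that line. Then*
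$$\sum_{F\subset\Omega,\ \nu\succ F}(-1)^{\dim F}=0.$$

*Proof.* The cone $\overline\Omega\cap\ker\nu$ contains no line. Choose a linear form $\eta$ that is positive on its nonzero elements, and put $\nu'=\nu-\varepsilon\eta$ with $\varepsilon>0$ small.

Let $C$ be $\Omega$ or a face contained in $\Omega$. If $\nu\succ C$, then $\nu'\ge0$ on $C$ by compactness. Otherwise some nonzero $y\in\overline C$ has $\nu(y)\le0$, and then $\nu'(y)<0$. So $\nu\succ C$ if and only if $\nu'\ge0$ on $C$.

The set $C\cap\{\nu'<0\}$ is either empty, or relatively open and convex of dimension $\dim C$. Hence the compactly supported Euler characteristic $\chi_c(C\cap\{\nu'\ge0\})$ is $(-1)^{\dim C}$ if $\nu\succ C$, and $0$ otherwise. By additivity, the sum in the lemma equals $\chi_c(\Omega\cap\{\nu'\ge0\})$. This is $0$, because $\overline\Omega$ contains a line and so $\nu\not\succ\Omega$. ∎

**Lemma 3.2.** *Let $P=I\setminus\{j\}$. Let $M$ be an $H_P$-module with $\nu_t(\varpi_j)\neq0$ for all its weights. Then $\Lambda[i_PM]=0$.*

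*Proof.* Let $F_Q$ be the face spanned by the $\varpi_k$ with $k\notin Q$. For an $H_L$-module $N$ and a face $F$ fixed pointwise by $W_L$, let $N^F=\bigoplus_{\nu_t\succ F}N_t$. This is an $H_L$-summand of $N$. In this notation (1) reads
$$\Lambda[N]=\sum_Q(-1)^{\dim F_Q}\,i_Q\big((r_QN)^{F_Q}\big).$$
Since $W_Q$ fixes $F_Q$, the operation $N\mapsto N^{F_Q}$ commutes with induction to $H_Q$. So (F1) gives
$$\Lambda[i_PM]=\sum_{Q,w}(-1)^{\dim F_Q}\;i_L\big((r_LM)^{w^{-1}F_Q}\big),\qquad L=P\cap w^{-1}Q.$$

The cone $\{\alpha_i^\vee\ge0\text{ for }i\in P\}$ is a fundamental domain for $W_P$. Hence $(Q,w)\mapsto w^{-1}F_Q$ is a bijection onto the faces contained in it. For minimal $w$ we have $W_P\cap w^{-1}W_Qw=W_L$. Thus $L$ is the set of $i\in P$ for which $\alpha_i^\vee$ vanishes on $w^{-1}F_Q$. Put
$$\Omega_L=\{\alpha_i^\vee=0\text{ for }i\in L,\quad\alpha_i^\vee>0\text{ for }i\in P\setminus L\}.$$
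Then
$$\Lambda[i_PM]=\sum_{L\subset P}i_L\Big(\sum_{F\subset\Omega_L}(-1)^{\dim F}(r_LM)^F\Big).$$

Let $N$ be a composition factor of $r_LM$. Its weights are $W_L$-conjugate, so the forms $\nu_t$ all restrict to one form $\nu$ on the span of $\Omega_L$. Thus $N^F=N$ if $\nu\succ F$, and $N^F=0$ otherwise. The only line through $0$ in $\overline{\Omega_L}$ is $\mathbb R\varpi_j$, and $\nu(\varpi_j)\ne0$. By Lemma 3.1, $N$ contributes zero. ∎

*Proof of Theorem 1.* If $M$ is tempered, then $M^J=0$ for $J\neq\emptyset$, so $\Lambda[M]=[M]$.

If $i_PN$ is a non-tempered standard module, choose $j\notin P$ with $\nu_t(\varpi_j)\ne0$ on the weights of $N$. Inducing in stages through $I\setminus\{j\}$ and applying Lemma 3.2 gives $\Lambda[i_PN]=0$. The first assertion now follows from (F2).

By (F1), each occurrence of a weight $t$ in $M$ contributes
$$\sum_{J\subset B(t)}(-1)^{|J|}\sum_{D(w)\subset J}e^{wt}=(-1)^{|B(t)|}\sum_{D(w)=B(t)}e^{wt}\tag{3}$$
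to $\operatorname{ch}\Lambda[M]$, the equality being inclusion–exclusion. This proves (2). ∎

## 4. Proof of Theorem 2

By (1), $\Lambda[M]-[M]$ is a combination of properly induced modules. So replacing $M$ by $\Lambda[M]$ changes neither $\mathrm{EP}(M,\cdot)$ nor $\Phi(M)$.

**Lemma 4.1.** *Suppose that all weights of $M$ lie in one residual orbit and that $\mathrm{EP}(M,M)=1$. Then $\Lambda[M]=\pm[\delta]$ for a discrete series $\delta$.*

*Proof.* Every term of (1) has its weights in the same orbit. By Theorem 1 and (F3), $\Lambda[M]$ is an integral combination of discrete series. These are orthonormal, and the combination has norm $1$. ∎

Let $v$ be very general and let $\delta$ be a discrete series of $H(v)$. By (F3), $\operatorname{ch}\delta=\sum n_re^{r(v)}$ with monomial points $r$, which are unique because $v$ is very general. A *transport* of $\delta$ to $v'$ is an $H(v')$-module that has the same type as $\delta$ and has character $\sum n_re^{r(v')}$.

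**Lemma 4.2.** *A transport exists for every positive $v'$.*

*Proof.* We use the standard construction of decomposition maps. The subring of $\mathbb C$ generated by $\overline{\mathbb Q}$ and the rational powers of the $v_s$ is a group algebra over $\overline{\mathbb Q}$. So $v_s^\rho\mapsto(v'_s)^\rho$ defines a $\overline{\mathbb Q}$-algebra map from it to $\mathbb C$. By the extension theorem for places, this extends to a homomorphism $\psi:O\to\mathbb C$, where $O$ is a valuation ring of the field $\mathbb C$.

The algebra $H_O=\bigoplus_wON_w$ is a finite module over its central subalgebra $O[X]^W$, which acts on $\delta$ by scalars in $O$. So a basis of $\delta$ generates an $H_O$-module $\mathcal L$ that is finitely generated over $O$. Being torsion free over a valuation ring, $\mathcal L$ is free, of rank $\dim\delta$.

Put $M=\mathcal L\otimes_{O,\psi}\mathbb C$. This is an $H(v')$-module, and
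$$\operatorname{tr}(h\otimes1\mid M)=\psi(\operatorname{tr}(h\mid\delta))\qquad(h\in H_O).$$
Taking $h=\theta_x$ and using linear independence of the characters of $X$ gives the required $\operatorname{ch}M$. Taking $h=N_w$, with $w$ in a finite parabolic subgroup, shows that the types agree. ∎

*Proof of Theorem 2.* Let $M_a$ be any transport of $\delta_a$ to $v'$. The $M_a$ are orthonormal, since EP depends only on types. If $r_a(v')$ is residual, Lemma 4.1 gives $\Lambda[M_a]=\pm[\delta_a']$ for a discrete series $\delta'_a$. These are distinct by orthogonality, and (2) gives their characters.

Conversely, let $\delta'$ be a discrete series of $H(v')$. Very general parameters are dense, so by (F5) we can deform $\delta'$ to a discrete series at a very general $v''$. Transport the result to $v$. We obtain an $H(v)$-module $M$ of the same type as $\delta'$, with weights in an orbit $Wr(v)$ such that $r(v'')$ is residual.

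An equality between monomials holds at $v$ exactly when it holds at $v''$. So $r(v)$ is residual, and Lemma 4.1 gives $\Lambda[M]=\pm[\delta_a]$ for some $a$. Therefore
$$\mathrm{EP}(\delta',M_a)=\mathrm{EP}(M,\delta_a)=\pm1.$$
It follows that $Wr_a(v')$ is the central character of $\delta'$, so it is residual. Then $\mathrm{EP}(\delta',\delta'_a)\ne0$, and $\delta'\cong\delta_a'$. ∎

## 5. Signs and formal degrees: proof of Theorem 3(a)

### 5.1 The modules $S^{\boldsymbol\lambda}$

In $H_n$ we have $\theta_1=N_0N_1\cdots N_n\cdots N_1$ and $\theta_{k+1}=N_k^{-1}\theta_kN_k^{-1}$. So $\theta_k$ acts on $S^{\boldsymbol\lambda}$ as $-v_0^{-1}$ times the Jucys–Murphy element $N_k\cdots N_n\cdots N_k$. Hoefsmit's seminormal form [GP, §10.1] then gives the following description.

* There is a basis indexed by the fillings of $\boldsymbol\lambda$ with $1,\dots,n$ that decrease along rows and columns.
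* If $k$ occupies the cell $(i,j)$ of $\lambda^p$, then $\theta_k$ acts by $z_p(j-i)$.
* For $k<n$, $N_k$ sends a filling to a combination of itself and the filling with $k,k+1$ exchanged. The coefficients depend only on the two cells. The generator $N_n$ acts by a scalar determined by the cell containing $n$.

If $m_1,m_2>n$, every letter that occurs has modulus less than $1$, so every $S^{\boldsymbol\lambda}$ is a discrete series. At very general parameters, the number of discrete series equals the number of bipartitions of $n$ [OS2]. So at a very general point of this region the $S^{\boldsymbol\lambda}$ are all the discrete series.

The type of $S^{\boldsymbol\lambda}$ is constant in the parameters, and its weights are values of fixed monomial points. So the modules $S^{\boldsymbol\lambda}$ at other parameters are transports of these. By Theorem 2, at every parameter the discrete series are the classes $\pm\Lambda[S^{\boldsymbol\lambda}]$ with residual central character, each occurring once.

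By (F6), the central character is residual exactly when $\Phi(S^{\boldsymbol\lambda})\ne0$, and the sign is then that of $\Phi(S^{\boldsymbol\lambda})$. (Reading the sign from the formal degree is an idea used in [CO].) So Theorem 3(a) follows from the next proposition.

### 5.2 A hook formula

Put $[a]=q^{a/2}-q^{-a/2}$ and $[a]_+=q^{a/2}+q^{-a/2}$. Let $k_{\lambda\mu}(i,j)=\lambda_i+\mu'_j-i-j+1$, so that $k_{\lambda\lambda}$ is the hook length. Put
$$\mathcal N_{\lambda\mu}(a)=\prod_{\square\in\lambda}[a+k_{\lambda\mu}(\square)]_+\prod_{\square\in\mu}[a-k_{\mu\lambda}(\square)]_+\;>0.\tag{4}$$

**Proposition 5.1.** *For all real $m_\pm$,*
$$\Phi(S^{(\lambda,\mu)})=\frac{[1]^n}{\mathcal N_{\lambda\mu}(m_+)\,\mathcal N_{\lambda\mu'}(m_-)}\prod_{\square\in\lambda}\frac{[2m_1+d(\square)]}{[k_{\lambda\lambda}(\square)]}\prod_{\square\in\mu}\frac{[2m_2+d(\square)]}{[k_{\mu\mu}(\square)]}.\tag{5}$$
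*For regular $(\lambda,\mu)$, the absolute value of (5) is the formal degree of $\delta_{(\lambda,\mu)}$.*

*Proof.* Put $C_\lambda(z)=\sum_{(i,j)\in\lambda}z^{j-i}$ and $\nabla=2-z-z^{-1}$. We use two identities:
$$\mathsf N_{\lambda\mu}:=C_\lambda(z)+C_\mu(z^{-1})-\nabla C_\lambda(z)C_\mu(z^{-1})=\sum_{\square\in\lambda}z^{k_{\lambda\mu}(\square)}+\sum_{\square\in\mu}z^{-k_{\mu\lambda}(\square)},\tag{6}$$
$$\mathsf D_\lambda:=\tfrac12\nabla\big(C_\lambda(z)^2-C_\lambda(z^2)\big)+2C_\lambda(z^2)-C_\lambda(z)=\sum_{\square\in\lambda}z^{d(\square)}.\tag{7}$$
Identity (6) is the case $t_1t_2=1$ of the computation in [NY, Theorem 2.11].

To prove (7), let $b_i=\lambda_i-i$ for $i\le n$ and $P(z)=\sum_iz^{b_i}$. The numbers $a_j=j-1-\lambda'_j$ form the complement of $\{b_i\}$ in $\mathbb Z_{\ge-n}$. We have $(i,j)\in\lambda$ if and only if $a_j<b_i$, and then $d(i,j)=a_j+b_i+1$. Hence
$$\sum_{\square\in\lambda}z^{d(\square)}=z\left(\frac{P(z^2)-z^{-n}P(z)}{z-1}-\frac{P(z)^2-P(z^2)}2\right).$$
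Substitute $P(z)=\frac{1-z^{-n}}{z-1}+(1-z^{-1})C_\lambda(z)$. The terms free of $C_\lambda$ cancel, as the case $\lambda=\emptyset$ shows. What remains is
$$(2-\tfrac12\nabla)C_\lambda(z^2)-C_\lambda(z)+\tfrac12\nabla C_\lambda(z)^2,$$
which proves (7).

Both sides of (5) are real analytic in $(m_1,m_2)\in\mathbb R^2$. So we may assume $m_1,m_2>n$, where the left side is $\operatorname{fd}(S^{(\lambda,\mu)})$.

Put $A_1=q^{m_1}$, $A_2=-q^{m_2}$ and $\langle z\rangle=|z-1|/|z|^{1/2}=\langle z^{-1}\rangle$. Let $s_1,\dots,s_n$ be the numbers $A_1q^{j-i}$ for $(i,j)\in\lambda$ and $A_2q^{j-i}$ for $(i,j)\in\mu$. The formal degree theorem of [CKK] states that
$$\operatorname{fd}={\prod_{i<j,\ \pm}}'\frac{\langle s_is_j^{\pm1}\rangle^2}{\langle qs_is_j^{\pm1}\rangle\langle q^{-1}s_is_j^{\pm1}\rangle}\ \ {\prod_i}'\frac{\langle s_i^2\rangle^2}{\prod_{\pm}\langle A_1^{\pm1}s_i\rangle\langle A_2^{\pm1}s_i\rangle}.$$
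Zero factors are omitted, and their prefactor $q^{n^2-n+nm_+}$ has been absorbed by the normalization of $\langle\cdot\rangle$.

Record a product $\prod_k\langle aq^k\rangle^{f_k}$ by the Laurent polynomial $\sum f_kz^k$. The factors that depend on the $m_p$ are recorded as follows.

| $a$ | $A_1^2$ | $A_2^2$ | $A_1/A_2=-q^{m_+}$ | $A_1A_2=-q^{m_-}$ |
|---|---|---|---|---|
| polynomial | $\mathsf D_\lambda$ | $\mathsf D_\mu$ | $-\mathsf N_{\lambda\mu}$ | $-\mathsf N_{\lambda\mu'}$ |

The remaining factors have $a=1$. The square of their product is recorded by $-\mathsf N_{\lambda\lambda}-\mathsf N_{\mu\mu}-n\nabla$, with the constant term omitted. Now (6) and (7) give (5). ∎

## 6. The determinants: proof of Theorem 3(b)–(d)

We use the standard fact that $\operatorname{ch}$ is an injective ring homomorphism from $\mathcal R$ to the shuffle algebra (Bernstein, Zelevinsky; see [Va]).

Regard $Z_p$ as a unitriangular matrix indexed by $\{-n,\dots,n-1\}$. The antipode of the shuffle algebra is signed reversal, so
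$$Z_p^{-1}(b,a)=(-1)^{b-a}Z_p^*(b,a).$$
Therefore
$$E_p^K(b,a)=\sum_{k=0}^KZ_p(b,b-k)Z_p^{-1}(b-k,a)=\delta_{ab}-\sum_{c<b-K}Z_p(b,c)Z_p^{-1}(c,a).$$
Expanding $Z_p^{-1}$ as a geometric series gives
$$E_p^K(b,a)=\delta_{ab}+\sum_{r\ge1}(-1)^r\sum_{b-K>c_1>\dots>c_r=a}Z_p(b,c_1)\cdots Z_p(c_{r-1},c_r).\tag{8}$$

### 6.1 Restrictions of $S^{\boldsymbol\lambda}$

Via $\lambda\mapsto\{\lambda_i-i\}$, the $n$-element subsets of $\{-n,\dots,n-1\}$ correspond to the partitions in an $n\times n$ box. So the matrix $\mathbf Z=\bigwedge^nZ_1\otimes\bigwedge^nZ_2$ is indexed by pairs of such partitions, with entries
$$\mathbf Z(\boldsymbol\lambda,\boldsymbol\mu)=\prod_p\det\big(Z_p(\lambda^p_i-i,\mu^p_j-j)\big).$$
It is unitriangular with respect to inclusion.

Let $J=\{k_1<\dots<k_r\}$. The seminormal form gives
$$r_{I\setminus J}S^{\boldsymbol\lambda}=\bigoplus S^{\boldsymbol\lambda/\boldsymbol\mu_1}\boxtimes\dots\boxtimes S^{\boldsymbol\mu_{r-1}/\boldsymbol\mu_r}\boxtimes S^{\boldsymbol\mu_r},\tag{9}$$
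summed over the chains $\boldsymbol\lambda\supset\boldsymbol\mu_1\supset\dots\supset\boldsymbol\mu_r$ with $|\boldsymbol\mu_j|=n-k_j$. Here $S^{\boldsymbol\lambda/\boldsymbol\mu}$ is the type A module spanned by the decreasing fillings of the skew shape.

We have the known identity
$$[S^{\boldsymbol\lambda/\boldsymbol\mu}]=\mathbf Z(\boldsymbol\lambda,\boldsymbol\mu).\tag{10}$$
Here is a short proof. Let $\partial$ delete the first letter of a word if that letter is $z_p(c)$, and kill the word otherwise. This is a derivation of the shuffle algebra. It sends $\mathsf u_p(b,a)$ to $\mathsf u_p(b-1,a)$ if $b=c$, and to zero otherwise.

So on $\operatorname{ch}\mathbf Z(\boldsymbol\lambda,\boldsymbol\mu)$ it lowers by one the part $\lambda_i^p$ with $\lambda_i^p-i=c$. The result is zero unless this removes a corner cell, since otherwise two rows coincide or a row vanishes. It acts on $\operatorname{ch}S^{\boldsymbol\lambda/\boldsymbol\mu}$ by the same rule. The two characters agree in degree zero, so they agree by induction on the degree. This proves (10).

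### 6.2 A Gauss factorization

**Lemma 6.1.** *Let $\mathcal P$ be a finite poset with a function $\mathcal E:\mathcal P\to\mathbb R$. Let $Z$ be a $\mathcal P\times\mathcal P$ matrix over a commutative ring, with $Z(b,b)=1$ and $Z(b,a)=0$ unless $a\le b$. There is a unique matrix $E$ such that*

*(i) $E(b,a)=\delta_{ab}$ whenever $\mathcal E(a)\le\mathcal E(b)$;*

*(ii) $(EZ)(b,a)=0$ whenever $\mathcal E(a)>\mathcal E(b)$.*

*Its entries are $E(b,a)=\sum(-1)^rZ(c_0,c_1)\cdots Z(c_{r-1},c_r)$, summed over the chains $b=c_0>\dots>c_r=a$ with $r\ge0$ and $\mathcal E(c_j)>\mathcal E(b)$ for all $j\ge1$.*

*Proof.* Fix $b$ and let $U=\{a:\mathcal E(a)>\mathcal E(b)\}$. Given (i), condition (ii) says that $Z(b,U)+E(b,U)Z(U,U)=0$. The block $Z(U,U)$ is unitriangular. Inverting it by a geometric series gives existence, uniqueness and the formula. ∎

Apply the lemma to $Z_p$ with $\mathcal E_p(b)=\frac12(m_p+b+\frac12)^2$. For $a<b$,
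$$\mathcal E_p(b)-\mathcal E_p(a)=\sum_{c=a+1}^b(m_p+c)=\tfrac12(b-a)(2m_p+a+b+1).\tag{11}$$
This is negative exactly when $b-a>K_p(b)$. By (8), the resulting matrix is $E_p(b,a)=E_p^{K_p(b)}(b,a)$.

Next apply the lemma to $\mathbf Z$ with $\mathcal E(\boldsymbol\lambda)=\sum_{p,i}\mathcal E_p(\lambda_i^p-i)$, and call the resulting matrix $\mathbf E$. By (11), every weight $t$ of a summand of (9) satisfies
$$|t_1\cdots t_{k_j}|=q^{\mathcal E(\boldsymbol\mu_j)-\mathcal E(\boldsymbol\lambda)}.$$
Also $B(t)=\{k:|t_1\cdots t_k|>1\}$. So $(S^{\boldsymbol\lambda})^J$ consists of the summands with $\mathcal E(\boldsymbol\mu_j)>\mathcal E(\boldsymbol\lambda)$ for all $j$. Comparing (1), (9) and (10) with Lemma 6.1 gives
$$\Lambda[S^{\boldsymbol\lambda}]=\sum_{\boldsymbol\mu}\mathbf E(\boldsymbol\lambda,\boldsymbol\mu)\rtimes S^{\boldsymbol\mu}.\tag{12}$$

We claim that
$$\mathbf E=\textstyle\bigwedge^nE_1\otimes\bigwedge^nE_2.$$
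By uniqueness, it suffices to check (i) and (ii) for the right side.

For (i), each nonzero off-diagonal entry $E_p(b,a)$ has $\mathcal E_p(a)>\mathcal E_p(b)$. So a nonzero term in the expansion of the $(\boldsymbol\lambda,\boldsymbol\mu)$ entry either uses only diagonal entries or forces $\mathcal E(\boldsymbol\mu)>\mathcal E(\boldsymbol\lambda)$.

For (ii), the product of the right side with $\mathbf Z$ is $\bigwedge^n(E_1Z_1)\otimes\bigwedge^n(E_2Z_2)$. Each nonzero entry $(E_pZ_p)(b,a)$ has $\mathcal E_p(a)\le\mathcal E_p(b)$. So a nonzero term in the $(\boldsymbol\lambda,\boldsymbol\mu)$ entry of this product forces $\mathcal E(\boldsymbol\mu)\le\mathcal E(\boldsymbol\lambda)$.

The claim follows. Together with (12) and (a), it proves **(b)**.

### 6.3 Weight characters

For a word $u$ of length $k$, put $\phi(u)=\sum_{w\in W_k,\ D(w)\subset\{k\}}wu$. Let $J=\{k_1<\dots<k_r\}$ cut a word into pieces $u_1,\dots,u_r,u$. Every signed permutation factors uniquely as a signed permutation of each piece, followed by a shuffle of the pieces. The shuffle preserves positivity of the roots belonging to each piece. Hence
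$$\sum_{D(w)\subset J}w(u_1\cdots u_ru)=\phi(u_1)*\dots*\phi(u_r)*u.\tag{13}$$
By (F1), it follows that $\operatorname{ch}(A\rtimes M)=\phi(\operatorname{ch}A)*\operatorname{ch}M$. By induction in stages, $\phi\circ\operatorname{ch}$ is a ring homomorphism on $\mathcal R$.

The proof of (10) also gives $\operatorname{ch}S^{\boldsymbol\mu}=\prod_p\det(\mathsf u_p(\mu_i^p-i,-j))$. Apply $\operatorname{ch}$ to (b) and use the Cauchy–Binet formula. We obtain a product of two determinants with entries
$$\sum_c\phi(\operatorname{ch}E_p^K(b,c))*\mathsf u_p(c,a),\qquad b=b_i^p,\quad a=-j,\quad K=K_i^p.$$
By (8) and (13), this entry equals
$$\sum_{J\subset\{K+1,\dots,b-a\}}(-1)^{|J|}\sum_{D(w)\subset J}w\,\mathsf u_p(b,a).$$
By the inclusion–exclusion in (3), this is $\mathsf g_p^K(b,a)$. This proves **(c)**.

### 6.4 Weyl group characters

For $A\in\mathcal R$ of degree $k$, let $f_A$ be the Frobenius characteristic of $A|_{S_k}\otimes\mathrm{sgn}$. Parabolic induction commutes with restriction to the finite Hecke algebra. So $A\mapsto f_A$ is a ring homomorphism, and
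$$\operatorname{Fr}(A\rtimes M)=f_A(\mathbf x,\mathbf y)\operatorname{Fr}M.$$
The images of $Z_p(b,a)$ and $Z_p^*(b,a)$ are $h_{b-a}$ and $e_{b-a}$. Also
$$\operatorname{Fr}S^{\boldsymbol\mu}=\det\big(h_{\mu_i^1-i+j}(\mathbf x)\big)\det\big(h_{\mu_i^2-i+j}(\mathbf y)\big).$$
Apply $\operatorname{Fr}$ to (b) and use Cauchy–Binet again. The identity
$$\sum_{l}(-1)^le_l(\mathbf x,\mathbf y)\,h_{N-l}(\mathbf x)=(-1)^Ne_N(\mathbf y)$$
turns the entries for $p=1$ into $G^{K_i^1}_{b_i^1+j}(\mathbf x;\mathbf y)$. For $p=2$, exchange the alphabets. This proves **(d)** and completes the proof of Theorem 3. ∎

All the underlying arrays are unitriangular, so each determinant may be reduced to size $\ell(\lambda^p)$.

## 7. The other tempered modules

Let $m_+=m_-=m_0\in\frac12\mathbb Z$ and $\boldsymbol\lambda=(\lambda,\emptyset)$, not necessarily regular. We drop the index $p=1$.

Call row $i$ *balanced* if it contains a cell with $2m_0+d(\square)=0$. This cell is then unique in its row. Removing its rim hook replaces $b_i$ by
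$$b_i^\circ=-2m_0-1-b_i=b_i-K_i.$$
For a set $U$ of balanced rows, let $\lambda\setminus U$ be the partition obtained by making these replacements for all $i\in U$.

By [CKK, §3], the limits at $m_0$ of their tempered delimits are irreducible modules $L_{\lambda,U}$, indexed by the sets $U$ of balanced rows. Step 1 of their algorithm states that $\operatorname{ch}$ and $\operatorname{Fr}$ of $L_{\lambda,U}$ are those of
$$\sum_{U'\subset U}(-1)^{|U\setminus U'|}\Big(\prod_{i\in U'}Z(b_i,b_i^\circ)\Big)\rtimes\lim_{m\searrow m_0}\mathsf{ds}_m(\lambda\setminus U').\tag{14}$$
They also show that every irreducible tempered module with positive real central character is induced from type A Steinberg modules and one $L_{\lambda,U}$.

**Corollary 4.** *Formulas (c) and (d) of Theorem 3 give $\operatorname{ch}L_{\lambda,U}$ and $\operatorname{Fr}L_{\lambda,U}$ after replacing $K_i$ by $K_i-1$ for $i\in U$ and multiplying by $(-1)^{|U|}$. Hence both characters of every irreducible tempered module with positive real central character are a single determinant times explicit type A factors.*

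*Proof.* The integers $K_i$ and the sign $\epsilon$ are constant on $[m_0,m_0+\frac12)$. So Theorem 3 computes the characters of the limits in (14).

For a balanced row, $K(b_i^\circ)=0$ and
$$E^{K_i-1}(b_i,\cdot)=E^{K_i}(b_i,\cdot)-Z(b_i,b_i^\circ)\,E^0(b_i^\circ,\cdot).$$
Expand the modified determinants multilinearly. The term indexed by $U'\subset U$ is $(-1)^{|U'|}\prod_{i\in U'}Z(b_i,b_i^\circ)$ times the determinant for $\lambda\setminus U'$, with its rows permuted. The computations of §§6.3–6.4 hold for any cut-offs $K\ge0$. So, to match (14), it suffices to show that this row permutation has sign $\epsilon(\lambda)\epsilon(\lambda\setminus U')$.

By the description of cells in §5.2, the number of cells with $2m_0+d<0$ is
$$\sum_i\#\{a:-n\le a<b_i,\ 2m_0+a+b_i+1<0\}-\#\{i<k:2m_0+b_i+b_k+1<0\}.$$
Replace one $b_i$ by $b_i^\circ$. The first sum does not change, since its $i$-th term counts the $a$ with $-n\le a<b_i^\circ$ both before and after. The second count changes by the number of $b_k$ strictly between $b_i^\circ$ and $b_i$. This is the number of row transpositions needed to restore decreasing order. Making the replacements one at a time proves the claim. ∎

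### A check against the source

Take $\lambda=(2,2,2)$, the example tabulated in [CKK], and recall that $\{\alpha,\beta\}\otimes\mathrm{sgn}=\{\beta',\alpha'\}$.

| Module | Cut-offs | $\operatorname{Fr}$ from the determinant |
|---|---|---|
| $\mathsf{ds}_m(\lambda)$, $\frac32<m<2$ | $(6,4,2)$ | $s_{222}(\mathbf x)$ |
| $\mathsf{ds}_m(\lambda)$, $1<m<\frac32$ | $(5,3,1)$ | $h_2(\mathbf x,\mathbf y)s_{22}(\mathbf x)-s_{222}(\mathbf x)$ |
| $L_{\lambda,\{3\}}$, $m_0=1$ | $(5,3,0)$ | $s_{33}(\mathbf x)+s_{32}(\mathbf x)e_1(\mathbf y)+s_{22}(\mathbf x)e_2(\mathbf y)$ |
| $\mathsf{ds}_m(\lambda)$, $0<m<\frac12$ | $(3,1,0)$ | $h_3(\mathbf x,\mathbf y)h_3(\mathbf y)-s_{33}(\mathbf y)$ |
| $\mathsf{ds}_m(\lambda)$, $-\frac12<m<0$ | $(2,0,0)$ | $s_{33}(\mathbf y)$ |

By Pieri's rule these have $1,5,3,9,1$ constituents. They agree term by term with the lists in [CKK].
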